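# The Burke property implies KPZ universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a growth model with a Burke property, a comparison principle and positive curvature converges to the directed landscape. No determinantal or moment formula for the model is used. The theorem covers all four beta-gamma polymers of Chaumont and Noack, for all parameters. It also covers an infinite-dimensional class of interacting diffusions that are not believed to be integrable, with the interaction held fixed. In particular, all these models have Tracy–Widom fluctuations from a point source and Baik–Rains fluctuations in equilibrium.

## 1. Introduction

Chaumont and Noack [CN] used a Burke-type stationarity to prove the exponents 1/3 and 2/3 for the log-gamma, strict-weak, beta and inverse-beta polymers. This method has given orders of magnitude. Limit laws have required additional integrable structure, specific to each model. We show that this additional structure is unnecessary.

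### Previous results

*Polymers.* The exponents are proved in [S, CN, BRS], and tail bounds in [LS]. Tracy–Widom limits are known for the log-gamma polymer [BCR, BCD]. Under restrictions on parameters or directions, they are also known for the strict-weak [CSS, OO] and beta [BC, OPR] polymers. For the inverse-beta polymer the limit was derived non-rigorously in [TL]. To my knowledge, convergence to the directed landscape is known only for the log-gamma polymer among the four [Z].

*Non-integrable models.* Weiss, Ferrari and Spohn [WFS] conjectured that the system
$$dH_j=-V'(H_j-H_{j-1})\,dt+dB_j \tag{1}$$
lies in the KPZ class for generic $V$. The solvable case $V(u)=e^{-u}$ is the O'Connell–Yor polymer [OY], whose limit laws are known [IS, V]. For a class of general $V$, the best results are a stationary variance of order $N^{2/3}$ [LNS] and tail bounds [LS]. The KPZ limit laws known for non-integrable models, such as [QS, R], require a perturbative limiting regime; see the discussion in [DZ, §1.2].

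### Burke chains

Let $U=\{0,1\}$ (discrete time) or $U=[0,1]$ (continuous time). Call $f:U\to[-\infty,\infty)$ *admissible* if it is continuous and is either identically $-\infty$ or finite at all positive times.

A *chain* consists of i.i.d. noise variables $(\omega_{j,t})_{j,t\in\mathbb Z}$ and a measurable map $\Theta$. Given $a\in[-\infty,\infty)$ and an admissible $f$, the value $\Theta(a,f,\omega)$ is an admissible path starting at $a$. A *solution* satisfies
$$H_j(t+\cdot)=\Theta\big(H_j(t),\,H_{j-1}(t+\cdot),\,\omega_{j,t}\big),\qquad t\in\mathbb Z.$$
On a quadrant $\{j\ge j_0,\ t\ge s\}$, a solution is determined by the boundary path $H_{j_0}$ and the initial heights. Let $G(i,s;j,t)$ be the value of $H_j(t)$ when $H_i(s)=0$ and all other initial and boundary data are $-\infty$.

A *Burke chain* is a chain satisfying the following four conditions.

**(A1) Monotonicity.** $\Theta$ is nondecreasing in $(a,f)$, and $\Theta(a+c,f+c,\omega)=\Theta(a,f,\omega)+c$ for $c\in\mathbb R$.

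**(A2) Subadditivity.** For some $\alpha>0$, with $a\oplus b=\alpha^{-1}\log(e^{\alpha a}+e^{\alpha b})$,
$$\Theta(a\oplus a',f\oplus f',\omega)\le\Theta(a,f,\omega)\oplus\Theta(a',f',\omega).$$

**(A3) Burke property.** There are a law $\nu$ on $\mathbb R$ and a law $Q$ on finite admissible paths with $f(0)=0$, under which $|u|$ and $\max|f|$ have some exponential moment. Let $\kappa$ and $\chi$ be the cumulant generating functions of $u\sim\nu$ and of $f(1)$ under $Q$. Put
$$\nu_\lambda(du)=e^{\lambda u-\kappa(\lambda)}\nu(du),\qquad Q_\lambda(df)=e^{-\lambda f(1)-\chi(-\lambda)}Q(df).$$
For all small $|\lambda|$, if $(a,f)\sim\nu_\lambda\otimes Q_\lambda$ is independent of $\omega$ and $\hat f=\Theta(a,f,\omega)$, then $(\hat f(1)-f(1),\hat f-a)\sim\nu_\lambda\otimes Q_\lambda$.

**(A4) Nondegeneracy.** The cumulants $\kappa_k=\kappa^{(k)}(0)$ and $\chi_k=\chi^{(k)}(0)$ satisfy $\kappa_2,\chi_2>0$ and $\chi_2\kappa_3+\kappa_2\chi_3>0$. The negative part of $G(0,0;j,1)$ is integrable for each $j\ge0$.

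The *stationary solution* $H^\lambda$ has i.i.d. $\nu_\lambda$ initial gaps and an independent boundary path made of i.i.d. $Q_\lambda$ pieces. We normalize it by $H^\lambda_0(0)=0$.

Set
$$v=\frac{\chi_2}{\kappa_2},\qquad A_N=\Big(\frac{v\kappa_3+\chi_3}{2}\,N\Big)^{1/3},\qquad X_N=\frac{2A_N^2}{\kappa_2}.$$
A macroscopic point $(x,s)$ corresponds to time $\lfloor sN\rfloor$ and site $\lfloor v\lfloor sN\rfloor+xX_N\rfloor$. Define
$$\bar G(i,s;j,t)=G(i,s;j,t)-(j-i)\kappa_1-(t-s)\chi_1 .$$
Let $M_N(x,s;y,t)$ be $\bar G/A_N$ at the corresponding lattice points. Similarly, let $\mathfrak h_N(y,t)$ be $(H^0_j(n)-j\kappa_1-n\chi_1)/A_N$ at the point $(j,n)$ corresponding to $(y,t)$.

### Results

Write $\mathcal L$ for the directed landscape, and $B$ for an independent two-sided Brownian motion of variance 2 with $B(0)=0$.

**Theorem 1.** *For every Burke chain, as $N\to\infty$:*

*(a) $M_N\to\mathcal L$ in finite-dimensional distributions, jointly in all four variables. In particular, $M_N(0,0;0,1)$ converges to the GUE Tracy–Widom law.*

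*(b) For $t>0$, the process $\mathfrak h_N(\cdot,t)$ converges to $\sup_x[B(x)+\mathcal L(x,0;\cdot,t)]$ in finite-dimensional distributions, with all moments. In particular, $\mathfrak h_N(0,1)$ converges to the Baik–Rains law.*

**Corollary 2 (polymers).** *Theorem 1 holds for the log-gamma, strict-weak, beta and inverse-beta polymers, for all parameters in [CN]. In (a), $G$ may be replaced by the point-to-point free energy.*

As the boundary parameter varies, this covers every interior direction. The one exception is the law-of-large-numbers direction of the beta random walk, where KPZ behavior is not expected. For that model one also exchanges the two axes. Part (b) sharpens the variance bounds of [CN] to
$$\operatorname{Var}\log Z_{\lfloor vN\rfloor,N}\sim A_N^2\operatorname{Var}(\text{Baik–Rains}).$$

**Corollary 3 (diffusions).** *Let $V\in C^2$ be convex and not affine, with $e^{\alpha u}V''(u)$ nonincreasing for some $\alpha>0$. Normalize $V'(+\infty)=0$, and fix $\theta>0$. Then Theorem 1 holds for (1), with $\nu\propto e^{-V(u)-\theta u}du$ and $\chi(\lambda)=\theta\lambda+\lambda^2/2$.*

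This class contains all the "O'Connell–Yor type" potentials of [LNS], for example $e^{-u}+e^{-2u}$. So the conjecture of [WFS] holds for that class. Polymers with arbitrary i.i.d. weights are not covered, since they lack (A3).

### Method

Transition probabilities of the KPZ fixed point are Fredholm determinants of a Brownian hitting kernel. We show that these determinants are approximate martingales for any Burke chain. Stationarity identifies the mean increment of the kernel. Spatial independence and a Karlin–McGregor path swap show that the higher minors of the increment have negligible mean.

Two earlier ideas motivated this. For TASEP, [NQR2] verify the backward equation using rank-one changes of the kernel. Comparison over short time slabs appears in [DZ].

## 2. Results we use

Functions equal $-\infty$ off their support. Put
$$\langle g,h\rangle=\sup(g+h),\qquad \langle g,M_{s,t},h\rangle=\sup_{x,y}\,[g(x)+M(x,s;y,t)+h(y)].$$

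**(F1)** [DOV; NQR1, Cor. 4.2; MQR, Thm 4.5] The landscape $\mathcal L$ is continuous, has independent stationary time increments, and satisfies metric composition. The quantity $\mathcal L(x,s;y,t)+(x-y)^2/(t-s)$ is $O((t-s)^{1/3})$ up to logarithmic factors [DOV, Cor. 10.7]. The process $\sup_x[h(x)+\mathcal L(x,0;\cdot,t)]$ is the KPZ fixed point started from $h$. The variables $\langle f,\mathcal L_{0,t},h\rangle$ and $\langle h,\mathcal L_{0,t},f\rangle$ have the same law.

**(F2)** [MQR, Thm 4.5; BR; CFS] The process $\sup_x[B(x)+\mathcal L(x,0;\cdot,t)]$ has the increments of $B$. Its value at $0$ is $t^{1/3}$ times a Baik–Rains variable, which has mean zero.

**(F3)** [MQR, §4.1; QR, §1.1] Let $f$ have finite support $\{x_i\}$, and let $h$ have finite support in $[-R,R]$. Let $P^{\rm hit}(p,p')$ be the transition density on $[-R,R]$ of variance-2 Brownian motion, restricted to paths that hit the hypograph of $h$. Then
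$$\mathbb P(\langle h,\mathcal L_{0,\tau},f\rangle\le0)=\det(I+E-K)\quad\text{on }\textstyle\bigoplus_iL^2(-f(x_i),\infty).$$
Here $E_{ij}=e^{(x_j-x_i)\partial^2}1_{x_i<x_j}$ and
$$K_{ij}(u,u')=\iint \mathsf A_{\tau,-R-x_i}(p-u)\,P^{\rm hit}(p,p')\,\mathsf A_{\tau,x_j-R}(p'-u')\,dp\,dp',$$
$$\mathsf A_{\tau,x}(p)=\frac1{2\pi i}\int_{q+i\mathbb R}e^{\tau z^3/3+xz^2+pz}dz\qquad(\tau q+x>0).$$

**(F4)** [DZ, Thm 1.3 and Remark 1.4] Let $\mathcal K_{s,t}$, for rational $s\le t$, be random operators on finite rational combinations of narrow wedges. Suppose that:

- each $\mathcal K_{s,t}f$ has the law of the KPZ fixed point from $f$ at time $t-s$;
- operators over disjoint time intervals are independent;
- the operators commute with adding constants;
- $g\le\mathcal K_{s,r}f$ implies $\mathcal K_{r,t}g\le\mathcal K_{s,t}f$.

Then $\mathcal K_{s,t}f=\sup_x[f(x)+\mathcal L(x,s;\cdot,t)]$ for a directed landscape $\mathcal L$. The rationals may be replaced by any countable dense set.

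## 3. The corollaries

**Proof of Corollary 2.** Take $\Theta(a,f)(1)=\log(Y^1e^{f(1)}+Y^2e^a)$, where $(Y^1,Y^2)$ are the bulk edge weights. Then (A1) holds, and (A2) holds with equality for $\alpha=1$.

Let $\nu$ and $Q$ be the laws of the logarithms of the boundary weights $R^1$ and $R^2$. Tilting by $\lambda$ changes the Mellin parameters of [CN] to $(a_1+\lambda,a_2-\lambda)$. So (A3) is [CN, Prop. 2.3]. The curvature inequality in (A4) is [CN, Lemma C.2], and the logarithms of the weights are integrable.

The quantity $e^G$ counts paths whose first step is vertical. The full partition function therefore satisfies
$$G(i,s;j,t)\le\log Z(i,s;j,t)=G(i,s-1;j,t)-\log Y^2_{(i,s)}.$$
The proof of Theorem 1 does not depend on how macroscopic points are rounded. So both sides have the same one-point limit law. Since they are ordered, their rescaled difference tends to zero in probability. ∎

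**Proof of Corollary 3.** Put $F=-V'$. It is nonnegative and nonincreasing, with $F(+\infty)=0$ and $F(u)\ge ce^{-\alpha u}-C$.

For finite $a$, let $\Theta(a,f,\omega)$ solve $dH=F(H-f)dt+d\omega$ from $a$, where $\omega$ is a standard Brownian motion. This is an ODE for $H-\omega$, with a unique global solution and a comparison principle. For $a=-\infty$, take the decreasing limit.

With $ce^{-\alpha u}-C$ in place of $F$, the equation has the explicit solution
$$e^{\alpha H(t)}=e^{\alpha b(t)}\Big(e^{\alpha a}+\alpha c\int_0^te^{\alpha(f-b)}\Big),\qquad b(t)=\omega(t)-Ct.$$
Comparison with this solution shows that the limit is admissible and that $G(0,0;j,1)$ has an integrable negative part. Condition (A1) also follows from comparison.

*Subadditivity.* The hypothesis on $V$ says that $\phi(r)=F(-\alpha^{-1}\log r)$ is convex on $[0,\infty)$. Take solutions $H_1,H_2$ with finite starting points and inputs $f_1,f_2$. Put $S=H_1\oplus H_2$ and $p_i=e^{\alpha(H_i-S)}$. By Jensen's inequality,
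$$(S-\omega)'=\sum_ip_i\,\phi(e^{\alpha(f_i-H_i)})\ge F(S-f_1\oplus f_2).$$
So $S$ is a supersolution. This gives (A2), which passes to decreasing limits.

*Burke property.* We use the reversibility argument of [OY]. Let $f(t)=\theta't+\omega'(t)$, where $\theta'=\theta-\lambda$ and $\omega'$ is an independent standard Brownian motion. Started from $\nu_\lambda$, the gap $u=H-f$ is a stationary reversible diffusion driven by $\omega-\omega'$. It is independent of $\omega+\omega'$. With $2I(t)=\int_0^tF(u)+\theta't+(\omega+\omega')(t)$, we have
$$f=I-\tfrac12(u-u(0)),\qquad H-H(0)=I+\tfrac12(u-u(0)).$$
Time reversal preserves the joint law of $u$ and the increments of $\omega+\omega'$. It sends $(u(0),f)$ to $(u(1),H(1)-H(1-\cdot))$. This proves (A3).

*Curvature.* Since $\chi_3=0$, we need $\kappa_3>0$. Let
$$p(u)=(u-\kappa_1)^2-(\kappa_3/\kappa_2)(u-\kappa_1)-\kappa_2$$
be the second orthogonal polynomial of $\nu$. Integration by parts gives $\int V'p\,d\nu=\int p'\,d\nu=-\kappa_3/\kappa_2$. The function $V'$ is concave and not affine. Subtracting the affine function that agrees with it at the two roots of $p$ shows that $\int V'p\,d\nu<0$. ∎

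## 4. A priori estimates

From now on we fix a Burke chain. All solutions use the same noise. Constants are uniform over small $|\lambda|$. Unless stated otherwise, the boundary site of $H^\lambda$ lies to the left of the region under discussion. Put
$$\mu_\lambda(j,t)=j\kappa'(\lambda)+t\chi'(-\lambda),\qquad v_\lambda=\chi''(-\lambda)/\kappa''(\lambda).$$
By (A4), $dv_\lambda/d\lambda\ne0$ at $\lambda=0$. Taylor expansion gives
$$\mu_{\lambda+\eta}(j,t)-\mu_\lambda(j,t)=\eta\kappa''(\lambda)(j-v_\lambda t)+O(\eta^2(|j|+t)).\tag{2}$$

Applying (A3) one cell at a time shows that $H^\lambda$, restricted to any subquadrant, is again stationary up to an additive constant. In particular, its gaps at any integer time are i.i.d. with law $\nu_\lambda$.

Conditions (A1) and (A2) extend by induction to solutions on a quadrant. So for initial data supported on $k$ sites,
$$\max_i[H_i(s)+G(i,s;j,t)]\le H_j(t)\le\max_i[H_i(s)+G(i,s;j,t)]+\alpha^{-1}\log k.\tag{3}$$
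In particular, $G$ is superadditive under concatenation.

To *kill* a solution outside a region means to reset the heights outside the region to $-\infty$ at every integer time. The analogue of (3) holds for killed solutions.

**Lemma 4.** *For $p,n,r\ge1$,*
$$\Big\|\sup\big\{|H^\lambda_j(t)-\mu_\lambda(j,t)|:0\le t\le n,\ |j-v_\lambda t|\le rn^{2/3}\big\}\Big\|_{L^p}\le C_p\,r\,n^{1/3}.$$

*Proof.* We write the proof for $\lambda=0$. The one-point estimate uses the exponential identity of Rains and of [EJS], as in [LS].

Let $H^{a,b}$ have boundary path $Q_a$ at site $0$ and initial gaps $\nu_b$. Weighting by $e^{(a-b)H_0(t)}$ turns $Q_a$ into $Q_b$. After this change of measure the gaps at time $t$ are i.i.d. $\nu_b$. Hence, for $j\ge0$ and integer $t$,
$$\mathbb Ee^{(a-b)H^{a,b}_j(t)}=e^{F(a)-F(b)},\qquad F(a)=j\kappa(a)-t\chi(-a).$$
A bar will denote subtraction of $\mu_0(j,t)$. Let $t$ be large, $\eta=t^{-1/3}$, and $j=\lfloor vt\rfloor-k\ge0$ with $k\geq0$. For $|a|,|b|\le2\eta$, the identity becomes
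$$\log\mathbb Ee^{(a-b)\bar H^{a,b}_j(t)}=-\tfrac12\kappa_2k(a^2-b^2)+O(1).\tag{4}$$

Let $C^a$ and $D^b$ be the values at $(j,t)$ generated by the boundary path alone and by the initial row alone. Then $\max(C^a,D^b)\le H^{a,b}_j(t)\le C^a\oplus D^b$.

For the upper tail take $k=0$. Using (4) with $(a,b)=(\eta,0)$ and $(0,-\eta)$ bounds $\mathbb Ee^{\eta\bar D^0}$ and $\mathbb Ee^{\eta\bar C^0}$. So $\mathbb E\exp(\eta\bar H^{0,0}_{\lfloor vt\rfloor}(t))\le C$.

For the lower tail take $k=\lfloor mt^{2/3}/\kappa_2\rfloor$, where $1\le m\le ct^{1/3}$. By (4) with $(0,\eta)$ and $(2\eta,\eta)$,
$$\mathbb P(\eta\bar H_j^{0,\eta}(t)\le1-m)\le Ce^{-m/2},\qquad \mathbb P(\eta\bar D^\eta\ge-m)\le Ce^{-m/2}.$$
Since $H^{0,\eta}_j(t)\le H^{0,0}_j(t)\oplus D^\eta$, we get $\mathbb P(\eta\bar H_j^{0,0}(t)\le-m)\le Ce^{-m/2}$. The centered sum of the remaining $k$ gaps obeys the same bound, by Chernoff's inequality.

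For $m>ct^{1/3}$, write $\bar H^{0,0}_{\lfloor vt\rfloor}(t)$ as the sum of two centered random walks with $O(t)$ steps. Chernoff's inequality then gives the bound $Ce^{-c'm}$ directly.

Thus $\|\bar H^0_{\lfloor vt\rfloor}(t)\|_p\le C_pt^{1/3}$. By stationarity, at integer times,
$$\|\bar H^0_j(t)-\bar H^0_{j'}(t')\|_p\le C_p\big(|t-t'|^{1/3}+|j-j'-v(t-t')|^{1/2}\big).$$
Kolmogorov chaining with $p>6$ proves the lemma for $r=1$ and integer times. Non-integer times add the maximum oscillation of $O(n^{5/3})$ pieces of law $Q$, whose $L^p$ norm is $O(\log(n+1))$. For general $r$, use $O(r)$ adjacent boxes. ∎

**Lemma 5 (localization).** *Let $1\le r\le n^{1/3}$ and $\mathcal T=\{(j,t):|j-v_\lambda t|\le rn^{2/3}\}$. A superscript $\mathcal T$ denotes killing outside this tube. With probability at least $1-C_pr^{-p}$, every solution $H\le H^\lambda+m$ satisfies*
$$H_j(n)\le H^{\mathcal T}_j(n)\oplus\big(H^\lambda_j(n)+m-cr^2n^{1/3}\big)\quad\text{for }|j-v_\lambda n|\le\tfrac12rn^{2/3}.$$
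*In particular, $H^\lambda_j(n)\le (H^\lambda)^{\mathcal T}_j(n)+C$ for these $j$.*

*Proof.* We may assume that $r$ is large. Take a small constant $c_1$ and put
$$\eta=c_1rn^{-1/3},\qquad D=\eta\kappa''(\lambda)rn^{2/3},\qquad Y=(H^{\lambda+\eta}\oplus H^{\lambda-\eta})-0.7D.$$
By (2) and Lemma 4, with the stated probability both of the following hold for $0\le t\le n$:

- $Y\ge H^\lambda$ on the collar $0.9\le|j-v_\lambda t|/(rn^{2/3})\le1.1$;
- $Y\le H^\lambda-0.1D$ on the central half of the tube.

We claim that $H\le H^{\mathcal T}\oplus(Y+m)$ in the tube at integer times. Suppose this holds at time $t$. By the collar bound, it also holds at time $t$ at the sites about to enter the tube on the right. For the same reason it holds throughout $[t,t+1]$ at the site just left of the tube. Conditions (A1) and (A2) then give it at time $t+1$. The bound on the central half finishes the proof. ∎

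**Lemma 6 (point source).** *For $r\ge1$,*
$$\liminf_{n\to\infty}\mathbb P\big(\bar G(0,0;j,n)\ge-Cr^2n^{1/3}\text{ whenever }|j-vn|\le n^{2/3}\big)\ge1-Cr^{-2}.$$

*Proof.* Let $1\le r\le c\ell^{1/3}$. We first show that, with probability at least $1-Cr^{-2}$,
$$\max_{|i|\le r\ell^{2/3}}\bar G(i,0;j,\ell)\ge-Cr^2\ell^{1/3}\quad\text{whenever }|j-v\ell|\le4r\ell^{2/3}.\tag{5}$$
These $j$ are covered by the central halves of nine tubes with $\lambda=O(r\ell^{-1/3})$. In each tube, (2) and Lemma 4 give $|H^\lambda-\mu_0|\le Cr^2\ell^{1/3}$ with the required probability. Lemma 5 and (3) then give (5).

Put $n_k=\lfloor2^{-k}n\rfloor$. Apply (5) between times $n_{k+1}$ and $n_k$, with $r(k+1)$ in place of $r$. The source interval of each step lies within the target interval of the step just before it in time. The losses sum to $O(r^2n^{1/3})$, and the failure probabilities sum to $O(r^{-2})$.

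Stop at a time $n'\asymp n^{1/10}$. The last source interval lies in $[0,2vn']$. By (A4) and superadditivity, the negative parts of $\bar G(0,0;j,n')$ over this interval have total expectation $O(n'^2)=o(n^{1/3})$. Concatenating the steps proves the lemma. ∎

## 5. One time step

We now use macroscopic coordinates. Let $\mathbb L_s=(\mathbb Z-v\lfloor sN\rfloor)/X_N$ be the lattice at time $s$. The noise variable $\omega_{j,t}$ is located at position $(j-vt)/X_N$.

Fix $L\ge1$, $R=L+2$, a finitely supported $f$, and $0<\tau_0<\tau_1$. Put
$$\Phi_\tau(h)=\mathbb P(\langle f,\mathcal L_{0,\tau},h\rangle\le0).$$

### 5.1 The determinant

Let $W$ be the measure on $C[-R,R]$ under which $g(0)$ has Lebesgue distribution and $g-g(0)$ is distributed as $B$. Put $\psi_z(u)=e^{-zu-Rz^2}$. For $h$ finitely supported in $[-R,R]$ and $\operatorname{Re}(z+z')>0$, define
$$S_h(z,z')=\int\psi_z(g(-R))\,\psi_{z'}(g(R))\,1_{\langle g,h\rangle>0}\,W(dg).$$
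Integrating out the height gives
$$S_h(z,z')=\frac{1}{z+z'}\,\mathbb E\big[\psi_z(B(-R))\,\psi_{z'}(B(R))\,e^{(z+z')\langle B,h\rangle}\big].\tag{6}$$

We write $O_*(\eta)$ for a function bounded by $C\eta\,e^{\gamma_0(|z|^2+|z'|^2)}$, where $\gamma_0$ depends only on $R$. Fix $\gamma>R$ larger than the finitely many values of $\gamma_0$ that occur below. Then fix $q$ with $\tau_0q>\gamma+\max|x_i|$. For kernels on $(q+i\mathbb R)^2$, let $\|S\|$ be the Hilbert–Schmidt norm of
$$\hat S(z,z')=e^{-\gamma|z|^2}S(z,z')e^{-\gamma|z'|^2}.$$
By (6), $\|S_h\|\le CS_h(q,q)$, and $S_h(q,q)\asymp e^{2q\max h}$.

Take $g$ to be minus the Brownian path in (F3). Fubini's theorem gives
$$K_{ij}(u,u')=\frac1{(2\pi i)^2}\iint e^{\tau(z^3+z'^3)/3-x_iz^2+x_jz'^2-uz-u'z'}S_h(z,z')\,dz\,dz'.$$
By the choice of $q$, this is $\hat S_h$ multiplied on each side by a Hilbert–Schmidt operator that does not depend on $h$. The operator $E$ is bounded and strictly triangular, so $\det(I+E-K)=\det(I-(I+E)^{-1}K)$.

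By cyclicity there are trace-class operators $\Gamma_\tau$, with trace norms bounded on $[\tau_0,\tau_1+1]$, such that $D_\tau(S)=\det(I-\Gamma_\tau\hat S)$ satisfies
$$\Phi_\tau(h)=D_\tau(S_h),\qquad D_{\tau+\varepsilon}(S)=D_\tau\big(e^{\varepsilon(z^3+z'^3)/3}S\big).\tag{7}$$

The main estimate of the paper is the following.

**Proposition 7.** *Fix $m$ and $s$. Let $\varepsilon$ be small and $N\ge N(\varepsilon)$. Let $h$ be supported in $\mathbb L_{s+\varepsilon}\cap[-L,L]$, with $S_h(q,q)\le m$. Define*
$$h'(x)=\max_y\,[M_N(x,s;y,s+\varepsilon)+h(y)],\qquad x\in\mathbb L_s\cap[-L-1,L+1].$$
*Then, uniformly in $h$ and $\tau\in[\tau_0,\tau_1]$,*
$$|\mathbb E\Phi_\tau(h')-\Phi_{\tau+\varepsilon}(h)|\le C_m\varepsilon^{6/5},$$
$$\mathbb E\min(S_{h'}(q,q),m)\le e^{q^3\varepsilon}S_h(q,q)+C_m\varepsilon^{6/5}.$$

Adding a constant $a$ to $h$ multiplies $S_h$, and each kernel built from it below, by $e^{(z+z')a}$. So in the kernel estimates we assume $\max h=0$. Set
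$$\delta=\varepsilon^{0.32},\qquad w=\varepsilon^{0.65}.$$
Then $\varepsilon^{2/3}\ll w\ll\delta^2$ and $\delta^4\ll\varepsilon^{6/5}$, each by a power of $\varepsilon$. An event is *negligible* if its probability is $O(\varepsilon^p)$ for every $p$ when $N\ge N(\varepsilon)$.

### 5.2 A local version of the evolution

Abbreviate $M(x,y)=M_N(x,s;y,s+\varepsilon)$. Let $M^y$ be the same kernel for the evolution killed outside $[y-w/2,y+w/2]$. For $g\in C[-R,R]$ and $|y|\le L+1$, let $\Delta_g(y)$ be the quantity
$$\max_{x\in\mathbb L_s}[g(x)+M^y(x,y)]-g(y),$$
truncated to $[-\delta,\delta]$. Put $\tilde g=g+\Delta_g$.

By construction, $|\Delta_g|\le\delta$. Moreover, $\Delta_g(y)$ depends only on the increments of $g$ and the noise located in $[y-w,y+w]$.

**Lemma 8.** *Let $B$ be independent of the noise.*

1. *Outside a negligible event, for all $|y|\le L$, the value $\tilde B(y)$ is within $\varepsilon^{10}$ of $\max_{x\in\mathbb L_s\cap[-L-1,L+1]}[B(x)+M(x,y)]$.*
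2. *There is a coupling with a copy $B'$ of $B$ such that, outside a negligible event, $|\tilde B-\tilde B(0)-B'|\le\varepsilon^{10}$ on $[-L-1,L+1]$.*
3. *For $b\in\{0,\pm1\}$ and $g(x)=B(x)+2bx$, we have $\mathbb E\Delta_g(0)=\varepsilon b^2+O(\varepsilon^{10})$.*

*Proof.* Run the stationary solution with $\lambda=b/A_N$ from time $s$. Let $g_N$ and $g_N'$ be its profiles at times $s$ and $s+\varepsilon$, centered by $\mu_0$ and divided by $A_N$. By Donsker's theorem, we can couple the initial gaps with $g=B+2bx$, independently of the noise, so that $g_N\to g$ uniformly on $[-R,R]$.

Cover $[-L-1,L+1]$ at the final time by the central halves of $O(1/w)$ tubes of radius $w/8$ and direction $v_\lambda$. These tubes move by only $O(\varepsilon)$ during the step. So the tube used for $y$ stays inside $[y-w/2,y+w/2]$.

Apply Lemma 5 with $r\asymp w\varepsilon^{-2/3}$, together with (3). Outside a negligible event,
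$$g_N'(y)-o(1)\le\max_x[g(x)+M^y(x,y)]\le\max_{x\in\mathbb L_s\cap I}[g(x)+M(x,y)]\le g'_N(y)+o(1)$$
whenever $[y-w,y+w]\subset I\subset[-R,R]$. Here $o(1)$ refers to $N\to\infty$.

Lemma 4, applied to $O(\varepsilon^{-2/3})$ boxes, gives $|g_N'-g|\le\delta/2$ outside a negligible event. On that event the truncation is inactive, so $\tilde g=g_N'+o(1)$. This proves part 1. Part 2 follows because $g_N'$ has i.i.d. increments.

For part 3, the variable $g_N'(0)-g_N(0)$ is bounded in $L^2$. Its mean is
$$\frac{\varepsilon N(v\kappa_3+\chi_3)\lambda^2}{2A_N}+o(1)=\varepsilon b^2+o(1).\qquad∎$$

Let $\tilde S$ be defined like $S_h$, with $\langle\tilde g,h\rangle$ in place of $\langle g,h\rangle$. It is a function of the noise. By (6), $\tilde S=S_h+O_*(\delta)$ deterministically.

We also have, outside an event of probability $O(\varepsilon^2)$,
$$S_{h'}=\tilde S+O_*(\varepsilon^2).\tag{8}$$
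Indeed, by Lemma 8(1) and Markov's inequality, for all noise outside such an event we have $|\langle B,h'\rangle-\langle\tilde B,h\rangle|\le\varepsilon^{10}$ with $B$-probability at least $1-\varepsilon^{10}$. Choosing one such $B$ of bounded norm shows that $\max h'\le C$. Now (8) follows from (6) and Cauchy–Schwarz.

### 5.3 The mean of the kernel

**Lemma 9.** *On $(q+i\mathbb R)^2$, we have $\mathbb E\tilde S=e^{\varepsilon(z^3+z'^3)/3}S_h+O_*(\delta^4)$.*

*Proof.* **Step 1: factorization.** In this step $z,z'$ are arbitrary complex numbers, and $h$ need not be supported on the lattice. Define
$$\begin{aligned}
V^+&=\exp\big(z'(\tilde B(L)-B(R))-z'^2(R-L)\big),\\
V^-&=\exp\big(z(\tilde B(-L)-B(-R))-z^2(R-L)\big),\\
\phi(g)&=\exp\big((z+z')\langle g,h\rangle-zg(-L)-z'g(L)-L(z^2+z'^2)\big).
\end{aligned}$$
By (6), on the contours,
$$(z+z')\,\mathbb E\tilde S=\mathbb E[V^-\phi(\tilde B)V^+],\qquad (z+z')S_h=\mathbb E\phi(B).$$
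The functional $\phi$ depends only on increments.

Put $y_i=L+3iw$ and
$$e_i=\exp\big(z'(\tilde B(y_{i-1})-\tilde B(y_i))-3wz'^2\big).$$
Then $V^+=e_1e_2e_3e_4V_4$, where $V_4$ is $V^+$ with $y_4$ in place of $L$. Telescoping gives
$$V^+=\sum_{k=1}^4\Big(\prod_{i<k}e_i\Big)O_k+O_0,\qquad O_k=V_4\prod_{k<i\le4}(e_i-1).$$
Each $e_i-1$ is $O_*(\delta)$ in any fixed $L^p$. So $O_0$ is $O_*(\delta^4)$ in any fixed $L^p$. Expand $V^-$ in the same way.

In the $k$-th term the interval $(y_{k-1},y_k)$ is unused, and its length exceeds $2w$. So the outer factor $O_k$ is independent of all the factors to its left. The same holds on the other side.

The remaining middle factor is $\phi(\tilde B)$ times some of the $e_i$ from each side. It is a function of the increments of $\tilde B$. By Lemma 8(2), replacing $\tilde B$ by $B'$ changes its expectation by $O_*(\varepsilon^{10})$. For $B'$, the $e_i$ have mean one and are independent of each other and of $\phi$. Hence
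$$\mathbb E[V^-\phi(\tilde B)V^+]=a_-(z)a_+(z')\,\mathbb E\phi(B)+O_*(\delta^4),\tag{9}$$
where $a_+=\sum_{k=1}^4\mathbb EO_k$ and its analogue $a_-$ do not depend on $h$.

**Step 2: the factor.** Apply (9) with $h$ equal to $0$ at the origin and $-\infty$ elsewhere. Then $\mathbb E\phi(B)=1$, so $a_-a_+=P+O_*(\delta^4)$, where
$$P(z,z')=\mathbb E\exp\big((z+z')\Delta_B(0)-zB(-w)-z'B(w)-w(z^2+z'^2)\big).$$

Since $|\Delta_B|\le\delta$ and $w\le\delta^2$, we can write $P(z,z')=P_0(\delta z,\delta z')$. Here $P_0$ is entire, $P_0(0,0)=1$, and $|P_0(\zeta,\zeta')|\le Ce^{C(|\zeta|^2+|\zeta'|^2)}$ uniformly in $\varepsilon$. So $P$ equals its cubic Taylor polynomial up to $O_*(\delta^4)$. On $|z|,|z'|\le3$ the same is true of $\log P$.

On this bidisc, the factorization gives $P(z,z')=P(z,0)P(0,z')+O(\delta^4)$. Also $P(z,-z)=1$. Therefore
$$\log P(z,z')=\pi(z)-\pi(-z')+O(\delta^4)$$
for a cubic polynomial $\pi$ with $\pi(0)=0$.

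By Cameron–Martin, $\partial_zP(b,-b)=\mathbb E\Delta_{B+2bx}(0)$ for real $b$. Lemma 8(3) and Cauchy's estimate give $\pi'(b)=\varepsilon b^2+O(\delta^4)$ for $b=0,\pm1$. So $\pi(z)=\varepsilon z^3/3$, up to coefficients of size $O(\delta^4)$.

It follows that $P=1+\varepsilon(z^3+z'^3)/3+O_*(\delta^4)$. On the contours this equals $e^{\varepsilon(z^3+z'^3)/3}+O_*(\delta^4)$. Insert this into (9). ∎

### 5.4 The minors of the fluctuation

We first count near-maxima of Brownian motion plus an arbitrary function. Partition $\mathbb R$ into consecutive intervals $J_i$ of length $\delta^2$. Let $\sigma$ be a standard Brownian motion on $[-R,R]$. Call $J_i$ *high* if
$$m_i:=\sup_{J_i}(\sigma+h)\ge\langle\sigma,h\rangle-4\delta.$$
Let $\mathcal N$ be the number of high intervals.

**Lemma 10.** *$\mathbb E\mathcal N^2\le\delta^{-o(1)}$, uniformly over $h$ finitely supported in $[-L,L]$.*

*Proof.* Take $\sigma(-R)=0$ and $\max h=0$. For a standard normal $Z$ and every $x$,
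$$\mathbb P(x-5\le Z\le x)\le K\,\mathbb P(Z>x)+\delta^{10},\qquad K=e^{C\sqrt{\log(1/\delta)}}.$$
This is seen by treating $x$ above and below $5+\sqrt{20\log(1/\delta)}$ separately.

Fix a level $a$. Condition on $\sigma$ up to the end of $J_{i-2}$. Then $m_i$, if finite, is the sum of an $N(0,\delta^2)$ variable and an independent variable. So, conditionally,
$$\mathbb P(a-5\delta\le m_i\le a)\le K\,\mathbb P(m_i>a)+\delta^{10}.$$

Count the even $i$ with $m_i\in[a-5\delta,a]$ that precede the first even $i$ with $m_i>a$. There is at most one first exceedance, and there are $O(\delta^{-2})$ intervals. So from any stage, the conditional expectation of the remaining count is at most $K+2$. Expanding the $p$-th power and conditioning successively bounds the $p$-th moment of the count by $p!(K+2)^p$. The same holds for odd $i$.

If $\langle\sigma,h\rangle\in(a-\delta,a]$, then $\mathcal N$ is at most the sum of these two counts. Sum over $a\in\delta\mathbb Z$ with $|a|\le1/\delta$. Other values of the maximum have superpolynomially small probability. This gives $\mathbb E\mathcal N^p\le C_p\delta^{-2}K^p$, hence $\mathbb E\mathcal N^2\le C_p\delta^{-4/p}K^2$, for every integer $p\ge2$. ∎

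Let $\Lambda^kS$ denote the exterior power of $S$, with kernel $\frac1{k!}\det[S(z_a,z_b')]_{a,b\le k}$. We give it the corresponding weighted Hilbert–Schmidt norm.

**Lemma 11.** *Let $\xi=\tilde S-\mathbb E\tilde S$. For $k=2,3$, we have $\|\mathbb E\Lambda^k\xi\|\le\delta^{4-o(1)}$, uniformly in $h$.*

*Proof.* **Step 1: reduction to a path integral.** Put $X(g)=1_{\langle\tilde g,h\rangle\le0}$. In this step and the next, $\mathbb E$ is over the noise. Let $\ell=(\log(1/\varepsilon))^{2/3}$ and $\mathcal D=\{g:|g(\pm R)|\le\ell\}$. Define
$$T(z,z')=\int_{\mathcal D}\psi_z(g(-R))\,\psi_{z'}(g(R))\,X(g)\,W(dg).$$
Then $\|T\|\le C\ell e^{2q\ell}=\delta^{-o(1)}$.

The difference $X(g)-\mathbb EX(g)$ vanishes unless $|\langle g,h\rangle|\le\delta$. In that case $|g(\pm R)|\le\delta+\operatorname{osc}g$. Gaussian tails therefore give $\|\xi+T-\mathbb ET\|=O(\varepsilon^{10})$.

Write $\zeta=T-\mathbb ET$, and let $\Pi$ denote antisymmetrization. Then
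$$\begin{aligned}
\mathbb E\Lambda^2T-\Lambda^2\mathbb ET&=\mathbb E\Lambda^2\zeta,\\
\mathbb E\Lambda^3T-\Lambda^3\mathbb ET&=\mathbb E\Lambda^3\zeta+3\,\Pi(\mathbb ET\otimes\mathbb E\Lambda^2\zeta)\Pi.
\end{aligned}$$
So it suffices to bound the left sides. Their kernels are
$$\frac1{k!}\int_{\mathcal D^k}\Psi\cdot\prod_a\psi_{z_a}(g_a(-R))\cdot\det[\psi_{z'_b}(g_a(R))]\;dW^{\otimes k},\tag{10}$$
where
$$\Psi=\mathbb E\prod_aX(g_a)-\prod_a\mathbb EX(g_a).$$

**Step 2: swapping paths.** Define the closed deterministic region
$$\mathcal F=\{(x,u):u+h(y)\le-2\delta\text{ whenever }|y-x|<2w\}.$$
If two of the paths meet at a point of $\mathcal F$, exchange their continuations after the first such meeting, breaking ties by their labels. This map is an involution. By the strong Markov property it preserves $W^{\otimes k}$. It also preserves $\mathcal D^k$, and it reverses the sign of the determinant in (10).

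Call $g$ *regular* if it varies by at most $\delta$ over distances at most $2w$. Since $w\ll\delta^2$, we may discard every tuple such that it or its image contains an irregular path. This changes (10) by $O(\varepsilon^{10})$ in norm.

Suppose a regular $g$ passes through $(x,u)\in\mathcal F$. Then $\tilde g+h\le0$ on $(x-2w,x+2w)$, whatever the noise. Hence
$$X(g)=X^{\rm left}(g)\,X^{\rm right}(g),$$
where each factor depends only on the path and the noise strictly on its own side of $x$. The two factors are independent.

The swap merely exchanges two of the right factors. It therefore preserves both terms of $\Psi$. So all tuples with a meeting in $\mathcal F$ cancel in (10).

**Step 3: the surviving tuples.** Let $Z_a=\{y:g_a(y)+h(y)>-\delta\}$. The variable $X(g_a)$ depends only on the noise within distance $w$ of $Z_a$. It vanishes identically if $\langle g_a,h\rangle>\delta$.

So $\Psi\ne0$ requires $\langle g_a,h\rangle\le\delta$ for all $a$. It also requires two of the sets, say $Z_1$ and $Z_2$, to be within distance $2w$. Put
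$$\mathcal C=\{y:\min(g_1,g_2)(y)+h(y)>-3\delta\}.$$

This set is nonempty. To see this, take points of $Z_1$ and $Z_2$ within $2w$ of each other. By regularity, the one with the larger value of $h$ lies in $\mathcal C$.

Moreover, $g_1$ and $g_2$ do not meet in $\mathcal F$. By regularity again, each of their meeting points is within $2w$ of $\mathcal C$.

**Step 4: their measure.** Put $\sigma=(g_1+g_2)/2$ and $\rho=(g_1-g_2)/2$. Up to a constant factor, $W^{\otimes2}$ makes these independent standard Brownian motions with Lebesgue-distributed heights.

Let $J_i$ and $J_j$ contain $\min\mathcal C$ and $\max\mathcal C$. On $\mathcal C$, both $g_1+h$ and $g_2+h$ lie in $(-3\delta,\delta]$. So the following two conditions hold.

1. $\langle\sigma,h\rangle\in(-3\delta,\delta]$, and $J_i$ and $J_j$ are high for $\sigma$.
2. $|\rho|\le2\delta$ somewhere in $J_i$ and somewhere in $J_j$. Also, $\rho$ has no zero to the left of $J_{i-1}$ or to the right of $J_{j+1}$.

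Integrating out the height, condition 1 has measure $4\delta\,\mathbb P(J_i,J_j\text{ high})$.

For condition 2, let $x_-$ be the left end of $J_{i-1}$ and $x_+$ the right end of $J_{j+1}$. Let $o_-$ and $o_+$ be the oscillations of $\rho$ on $J_{i-1}\cup J_i$ and $J_j\cup J_{j+1}$. Then $|\rho(x_\pm)|\le2\delta+o_\pm$.

The two outer intervals have length at least one. So, given $\rho$ on $[x_-,x_+]$, the probability of avoiding zero on both is at most $C|\rho(x_-)||\rho(x_+)|$. Integrating over $\rho(x_-)$, condition 2 has measure at most
$$C\,\mathbb E\big[(2\delta+o_-)^2(2\delta+o_+)\big]\le C\delta^3.$$

Summing over $i,j$, the surviving pairs have measure at most $C\delta^4\,\mathbb E\mathcal N^2$. By Lemma 10 this is $\delta^{4-o(1)}$. The third path, if present, and the factors $\psi$ contribute $\delta^{-o(1)}$ to the norm of (10). ∎

### 5.5 Proof of Proposition 7

Put $\bar S=\mathbb E\tilde S$. Use the series $D_\tau(S)=\sum_n(-1)^n\operatorname{tr}(\Lambda^n\Gamma_\tau\,\Lambda^n\hat S)$, and expand $\Lambda^n(\bar S+\xi)$ binomially.

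Antisymmetrizing in $n$ variables also antisymmetrizes any $k$ of them. So the part of degree $k$ in $\xi$ is a linear functional of $\Lambda^k\xi$:
$$D_\tau(\bar S+\xi)=D_\tau(\bar S)+\sum_{k\ge1}l_k(\Lambda^k\xi),\qquad \|l_k\|\le\frac{\|\Gamma_\tau\|_1^k}{k!}\,e^{\|\Gamma_\tau\|_1\|\bar S\|}.$$
The bound follows from $\|\Lambda^n\Gamma\|_1\le\|\Gamma\|_1^n/n!$.

The term $k=1$ has mean zero. The terms $k=2,3$ have mean of size at most $C_m\delta^{4-o(1)}$, by Lemma 11. The remaining terms total at most $C_m\delta^4$, since $\|\xi\|\le C_m\delta$. Lemma 9 and (7) now give
$$\mathbb ED_\tau(\tilde S)=\Phi_{\tau+\varepsilon}(h)+O(\varepsilon^{6/5}).$$

By (8), $\Phi_\tau(h')=D_\tau(\tilde S)+O(\varepsilon^2)$ outside an event of probability $O(\varepsilon^2)$. On that event both quantities are bounded. This proves the first assertion. The second follows from (8) and Lemma 9 at $z=z'=q$, since $\tilde S(q,q)\ge0$. ∎

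## 6. Proof of Theorem 1

Write $Y_N\lesssim Y$ if $\limsup\mathbb P(Y_N\ge a)\le\mathbb P(Y\ge a)$ for all $a$. Write $Y_N\gtrsim Y$ if $-Y_N\lesssim-Y$. Throughout, $s<t$ are fixed, $h$ is finitely supported, and $M=M_N$.

Iterating Proposition 7 gives an upper bound. Stationarity then forces equality.

**Proposition 12.** *If $\varphi$ is continuous on a compact set and $-\infty$ elsewhere, then $\langle\varphi,M_{s,t},h\rangle\lesssim\langle\varphi,\mathcal L_{s,t},h\rangle$.*

*Proof.* Take $s=0$ for notation. Fix a large $L$, a finitely supported $f$, and $\tau_0>0$. Let $\varepsilon=t/n$.

Let $h_n$ be $h$ rounded to $\mathbb L_t$. Going backward in time, let $h_k$ be the restriction to $[-L,L]$ of $(h_{k+1})'$, formed using the step $[k\varepsilon,(k+1)\varepsilon]$. Different steps use independent noise.

Restriction increases $\Phi_\tau$ and decreases $S_h(q,q)$. Apply Proposition 7 at each step, stopping as soon as $S_{h_k}(q,q)>m$. Its second assertion and optional stopping bound the probability of stopping by $C/m+C_m\varepsilon^{1/5}$, with $C$ independent of $m$. Its first assertion then gives
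$$\mathbb E\Phi_{\tau_0}(h_0)\ge\Phi_{\tau_0+t}(h_n)-C/m-C_m\varepsilon^{1/5}.\tag{11}$$

Using an independent landscape, put $f_0(x)=\max_{x'}[f(x')+\mathcal L(x',-\tau_0;x,0)]$. The left side of (11) equals $\mathbb P(\langle f_0,h_0\rangle\le0)$.

Run the chain from the rescaled data $f_0$, killed outside $[-L,L]$. Let $Z_N^L$ be the pairing of its final profile with $h_n$. By (3), $Z^L_N\le\langle f_0,h_0\rangle+o(1)$ for fixed $\varepsilon$. The variable $Z_N^L$ depends on neither $\varepsilon$ nor $m$.

In (11), let $N\to\infty$, then $\varepsilon\to0$, then $m\to\infty$. Since any constant may be added to $h$, continuity of $\mathcal L$ gives
$$Z_N^L\lesssim\langle f,\mathcal L_{-\tau_0,t},h\rangle.\tag{12}$$

Now fix $\eta>0$. Choose $\tau_0<\eta$ small, and let $f$ be the restriction of $\varphi$ to a fine finite net. By (F1), we can arrange that $f_0\ge\varphi-\eta/2$ with probability at least $1-\eta$. On this event, for large $N$, the killed solution from $\varphi$ has pairing at most $Z_N^L+\eta$.

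It remains to remove the killing. In macroscopic units, $\varphi$ lies below the stationary initial profile plus a tight random constant. Apply Lemma 5 with $r\asymp L$. With probability $1-O(L^{-1})$, the unkilled value is at most $o(1)$ plus the larger of the killed value and a tight variable minus $cL^2$. Use (12), and let $L\to\infty$ and then $\eta\to0$. ∎

**Proposition 13.** *Start the stationary solution at time $s$. Couple its rescaled initial profile, independently of the noise, so that it converges locally uniformly to $B$. Let $Y_N$ be the pairing of its time-$t$ profile with $h$, and let $Y=\langle B,\mathcal L_{s,t},h\rangle$. Then $Y_N\Rightarrow Y$ conditionally on any event $\mathcal E\in\sigma(B)$ of positive probability.*

*Proof.* By Lemma 5 and (3), with probability $1-O(K^{-1})$,
$$Y_N\le\langle B|_{[-K,K]},M_{s,t},h\rangle+o(1).\tag{13}$$
Condition on $B$, apply Proposition 12, and let $K\to\infty$. By Lemma 4, $Y_N$ is bounded in every $L^p$. So for every nondecreasing Lipschitz $\psi$,
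$$\limsup\mathbb E[\psi(Y_N);\mathcal E]\le\mathbb E[\psi(Y);\mathcal E].\tag{14}$$

The final profile has mean zero at the origin, and its increments converge to those of $B$. Hence $\mathbb EY_N\to\mathbb E\langle B,h\rangle$. By (F2), this limit equals $\mathbb EY$.

Let $\psi$ be nondecreasing and 1-Lipschitz. Apply (14) to $\psi(y)$ and to $y-\psi(y)$, on both $\mathcal E$ and $\mathcal E^c$. The four sequences sum to $\mathbb EY_N$, and their four upper bounds sum to $\mathbb EY$. So each sequence converges to its upper bound. ∎

As $h$ varies, the events $\{\langle\cdot,h\rangle\le0\}$ give all joint distribution functions. Proposition 13 and the moment bounds of Lemma 4 therefore prove **Theorem 1(b)**.

**Proposition 14.** *For finitely supported $f$ and $h$, we have $\langle f,M_{s,t},h\rangle\Rightarrow\langle f,\mathcal L_{s,t},h\rangle$.*

*Proof.* Proposition 12 gives the upper bound.

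For the lower bound, take a small $\eta>0$ and put $f^\eta(x)=\max_{|x'-x|\le\eta}f(x')$. For each $D$ there is a constant $b$ such that the event
$$\mathcal E=\big\{f(x)\le B(x)+b\le\max(f^\eta(x)+\eta,\ |x|-D)\ \text{ for all }x\big\}$$
has positive probability. By Proposition 13, conditionally on $\mathcal E$ we have $Y_N+b\gtrsim\langle f,\mathcal L_{s,t},h\rangle$.

On the other hand, (13) shows that, with conditional probability tending to one as $K\to\infty$,
$$Y_N+b\le\max\big(\langle f^\eta,M_{s,t},h\rangle+\eta,\ \langle\varphi_K,M_{s,t},h\rangle-D\big)+o(1).$$
Here $\varphi_K(x)=|x|$ on $[-K,K]$. Both terms in the maximum are independent of $\mathcal E$.

By Proposition 12, the second term is $\lesssim\langle|\cdot|,\mathcal L_{s,t},h\rangle-D$. This variable is finite by (F1) and does not depend on $K$. Letting $K\to\infty$ and then $D\to\infty$ gives
$$\langle f^\eta,M_{s,t},h\rangle\gtrsim\langle f,\mathcal L_{s,t},h\rangle-\eta.\tag{15}$$

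Finally, take a small $u>0$ and set $\eta=cu^{2/3}$. Apply Lemma 6 with $r=u^{-1/12}$ at each point of the support of $f$. By superadditivity, with probability at least $1-Cu^{1/6}-o(1)$,
$$\langle f,M_{s,t},h\rangle\ge\langle f^\eta,M_{s+u,t},h\rangle-Cu^{1/6}.$$
Apply (15) on $[s+u,t]$, and let $u\to0$. ∎

**Proof of Theorem 1(a).** Take a countable dense set containing the coordinates of interest. By Proposition 14, the values of $M_N$ on this set are tight. Let $M_\infty$ be any subsequential limit. It is superadditive and has independent time increments.

Put $\mathcal K_{s,t}f=\max_x[f(x)+M_\infty(x,s;\cdot,t)]$, with $\mathcal K_{s,s}$ the identity. By Proposition 14, for $s<t$ this has the finite-dimensional laws of the KPZ fixed point from $f$. So it extends to a continuous function with that law.

These operators commute with constants. Superadditivity gives the monotonicity condition in (F4). Therefore (F4) identifies $M_\infty$ as the directed landscape. ∎
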